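# Breaking the √(n/log n) barrier for polynomial optimization on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known polynomial-time approximation ratio for maximizing a degree-$d$ form on the real or complex unit sphere has been $O((n/\log n)^{(d-2)/2})$. We give a randomized polynomial-time algorithm with ratio $O\big(n^{(d-2)/2}/\exp((\log n)^{1/7})\big)$, a saving larger than every power of $\log n$. More generally, we save a factor $\Lambda\le\exp(c\sqrt{\log n})$ in time $n^{O(1)}\exp(O(\log^7\Lambda))$. Earlier algorithms needed time exponential in a power of $\Lambda$. For Best Separable State with perfect completeness, we save a power of $n$ in quasi-polynomial time.

## 1. Introduction

Fix $d\ge3$. The spectral norm of a $d$-linear form $\mathcal A$ on $\mathbb R^n$ is
$$\|\mathcal A\|=\max\{\mathcal A(v_1,\dots,v_d): |v_1|=\dots=|v_d|=1\}.$$
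An algorithm has *ratio* $R$ if it finds unit vectors of value at least $\|\mathcal A\|/R$.

### Previous results

He, Li and Zhang [1] obtained ratio $O(n^{(d-2)/2})$. So [2] improved this to
$$O\big((n/\log n)^{(d-2)/2}\big),\tag{1}$$
following work of Khot and Naor [3] on the hypercube. He, Jiang, Li and Zhang [4] reached (1) by random sampling. Fu, Jiang and Li [5], the starting point of this paper, extended it to complex multilinear forms and real-valued general conjugate forms. The same ratio is known for the nuclear norm [6].

These algorithms in effect estimate the Euclidean diameter of a convex body given by an oracle. For that task, $\sqrt{n/\log n}$ is optimal [7].

Semidefinite programming has stopped at the same point. Bhattiprolu et al. [8] obtain ratio $O((n/k)^{(d-2)/2})$ in time $n^{O(k)}$, and Jeronimo, Wu and Xu [9] recently reproved this. For cubics, Hsieh, Kothari, Pesenti and Trevisan [10] obtain $O(\sqrt n/\Lambda)$ in time $n^{O(1)}2^{O(\Lambda^2)}$. Better exponents are known for special inputs, such as nonnegative coefficients [8] or explicit sums of even powers [11]. To my knowledge, (1) has remained the best polynomial-time ratio for arbitrary tensors.

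### New results

All algorithms below are randomized and succeed with probability at least $1-2^{-n}$. Logarithms are natural, $c>0$ is a small absolute constant, and implied constants may depend on $d$.

**Theorem 1.** For $2\le\Lambda\le\exp(c\sqrt{\log n})$, the spectral norm of any $d$-linear form on $\mathbb R^n$ can be approximated with ratio
$$R=O\big(n^{(d-2)/2}/\Lambda\big)\qquad\text{in time}\qquad n^{O(1)}\exp(O(\log^7\Lambda)).$$
In particular, $\Lambda=\exp((\log n)^{1/7})$ takes polynomial time, and $\Lambda=\exp(c\sqrt{\log n})$ takes quasi-polynomial time.

**Corollary 2.** Within the same time bound, one can do the following.

1. Given a real form $p$ of odd degree $d$, find a unit $v$ with $p(v)\ge\Omega(1/R)\,p_{\max}$. For even $d$, find a unit $v$ with $p(v)-p_{\min}\ge\Omega(1/R)(p_{\max}-p_{\min})$. The extrema are over the sphere.
2. Obtain these guarantees for the conjugate form model $(G_S)$ of [5]. For its complex multilinear model $(L_S)$ on $\mathbb C^n$, obtain ratio $O(R)$.
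3. Approximate the tensor nuclear norm within a factor $O(R)$.

Under a natural promise, the method improves the exponent of $n$. The *stable rank* of a nonzero matrix $X$ is $\|X\|_F^2/\|X\|^2$.

**Theorem 3.** Let $\mathcal S\subseteq\mathbb R^{n\times n}$ be any subspace containing a rank-one matrix. For $2\le\Lambda\le n^c$, one can find a matrix in $\mathcal S$ of stable rank at most $n/\Lambda$ in time $n^{O(1)}\exp(O(\log^3\Lambda))$.

Thus, for real Best Separable State on a projector, value $1$ can be distinguished from value less than $n^{-1+c}$ in quasi-polynomial time. The method of [12], as sharpened in [9], gives stable rank $O(1+n/k^2)$ in time $n^{O(k)}$. It therefore needs time $\exp(n^{\Omega(1)})$ for this gap.

### Method and credit

The standard algorithm comes close to its worst ratio only when the norm of the tensor is close to the norm of its matrix flattening. We show that this regime admits a dimension-free ratio (Theorem 4). Let $x$ be the unknown maximizer. There are four steps.

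1. Second-order optimality at $x$ attaches to every vector $y$ a low-rank projector $P$. It nearly fixes $x$ whenever $\langle x,y\rangle$ is not tiny.
2. A semidefinite program gives a pseudo-distribution on pairs $(y,P)$ that puts noticeable weight on such $y$.
3. A weak test against $P$, applied to many copies of $x$, has an almost deterministic outcome. This creates an outlier eigenvalue in a Gaussian matrix, which reveals a vector correlated with $x$.
4. The copies of $x$ nearly lie in a small computable space, so the program stays small.

Several ingredients have precedents. Gaussian rounding through a $\sqrt{\log n}$ deviation comes from tensor decomposition [13]. Second-order optimality is used, for a different polynomial, in [9]. Compression by approximate projectors is modeled on algorithms for gapped spin chains [14]. Auxiliary variables are used to lower sum-of-squares degree in [10, 15].

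### Conventions and standard facts

I treat eigendecompositions, Gaussian sampling and semidefinite programming as exact. The certificates below have coefficients polynomially bounded in the stated running time, and all estimates tolerate correspondingly small errors. The usual approximate routines therefore suffice.

We use two known results.

**Banach's theorem [16].** A symmetric real multilinear form satisfies $\|T\|=\max_{|v|=1}|T(v,\dots,v)|$.

**Gaussian matrix bound [17].** A centered Gaussian symmetric $N\times N$ matrix $G$ satisfies
$$\mathbb E\operatorname{tr}\exp\big(G-\tfrac12\mathbb EG^2\big)\le N.\tag{2}$$
To obtain this form, write $G=\sum g_iC_i$ with independent standard normals $g_i$. Apply $\mathbb E\operatorname{tr}e^{H+X}\le\operatorname{tr}e^{H+\log\mathbb Ee^X}$ [17, Corollary 3.3] to one term at a time, using $\mathbb Ee^{g_iC_i}=e^{C_i^2/2}$.

## 2. The core theorem

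For a symmetric trilinear form $T$ on $\mathbb R^n$, let $T_v$ be the matrix of $T(v,\cdot,\cdot)$, and put $T_i=T_{e_i}$. The flattening norm is defined by
$$\|T\|_\flat^2=\max_{|v|=1}\|T_v\|_F^2=\Big\|\sum_iT_i^2\Big\|.$$

A general trilinear form $\mathcal A$ has a *symmetrization* on the direct sum of its three spaces. If $\Pi_1,\Pi_2,\Pi_3$ are the projections onto the summands, it is
$$T(v_1,v_2,v_3)=\frac{\sqrt3}{2}\sum_{\pi\in S_3}\mathcal A(\Pi_1v_{\pi(1)},\Pi_2v_{\pi(2)},\Pi_3v_{\pi(3)}).$$
Since $T(v,v,v)=3^{3/2}\mathcal A(\Pi_1v,\Pi_2v,\Pi_3v)$, Banach's theorem and AM–GM give $\|T\|=\|\mathcal A\|$. Unit vectors of $T$-value $t>0$ yield unit vectors of $\mathcal A$-value at least $3^{-3/2}t$: take the largest of the six terms and normalize.

The *tensor of a matrix subspace* $\mathcal S$ is the symmetrization of $\mathcal A(u,v,w)=u^\top\iota(w)v$. Here $\iota:\mathbb R^{\dim\mathcal S}\to\mathcal S$ is a linear isometry for the Frobenius norm.

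**Theorem 4.** Let $K\ge3$, and let $T$ be a symmetric trilinear form on $\mathbb R^n$ with $\|T\|_\flat^2\le K$ and $\|T\|\ge1$.

* **(a)** In time $n^{O(1)}e^{O(\log^7K)}$, one can find a unit $u$ with $\|T_u\|\ge e^{-O(\log^2K)}\|T\|$.
* **(b)** Suppose $T$ is given as the tensor of a subspace containing a rank-one matrix. Then in time $n^{O(1)}e^{O(\log^3K)}$, one can find a unit $u$ with $\|T_u\|\ge K^{-O(1)}\|T\|$.

Sections 3–5 prove this theorem. Throughout, $\lambda=\|T\|\ge1$, and $x$ is a fixed unit vector with $T(x,x,x)=\lambda$. First-order optimality gives $T_xx=\lambda x$.

In case (b) we choose $x$ as follows. Take unit vectors $a_1,a_2,a_3$ in the three summands with $\iota(a_3)=a_1a_2^\top$. Then $\lambda=1$, and we set $x=(a_1+a_2+a_3)/\sqrt3$.

The algorithm knows neither $x$ nor, in case (a), $\lambda$.

## 3. Filters, closures and compression

Let $0<\varepsilon<1/2$. An *$\varepsilon$-filter of cost $D$* is a finite family of $n\times n$ matrices $(B_\nu)$ with two properties:

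* $\sum_\nu B_\nu^\top B_\nu\preceq\varepsilon^2D\,I$.
* Some combination $B=\sum_\nu c_\nu B_\nu$ with $\sum c_\nu^2\le1$ satisfies $\|B-xx^\top\|\le\varepsilon$.

We write $\Psi_\varepsilon(X)=\sum_\nu B_\nu XB_\nu^\top$. The algorithm uses only $\Psi_\varepsilon$, so the coefficients $c_\nu$ may depend on $x$.

**Lemma 5.** There are $\varepsilon$-filters of the following costs, with $\Psi_\varepsilon$ computable from $T$ in time $\mathrm{poly}(n,\log(1/\varepsilon))$:
$$\text{(a)}\quad D(\varepsilon)=K^{\lceil\log_{4/3}(1/\varepsilon)\rceil}/\varepsilon^2,\qquad\qquad\text{(b)}\quad D(\varepsilon)=45K^3/\varepsilon^2.$$

*Proof.* (a) For a unit $v\perp x$, the value of the cubic at $x\cos t+v\sin t$ is
$$\lambda+3t^2\big(T(x,v,v)-\lambda/2\big)+O(t^3).$$
Hence $T(x,v,v)\le\lambda/2$. Also $\|T_x\|\le\lambda$. The matrix $B_*=\frac12(I+T_x/\lambda)$ therefore fixes $x$ and has spectrum in $[0,3/4]$ on $x^\perp$. With $\ell=\lceil\log_{4/3}(1/\varepsilon)\rceil$, we get $\|B_*^\ell-xx^\top\|\le\varepsilon$.

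Put $C_0=I/\sqrt2$ and $C_i=T_i/\sqrt2$ for $1\le i\le n$. Then $\sum C_i^2\preceq KI$. Moreover, $B_*$ is a combination of the $C_i$ with coefficient vector $(1,x/\lambda)/\sqrt2$, which has norm at most $1$. So the family of all products of $\ell$ of the $C_i$ is a filter of the stated cost. Its map $\Psi_\varepsilon$ is the $\ell$-th iterate of $X\mapsto\sum C_iXC_i$.

(b) The definition of $T$ gives $2\Pi_1T_x\Pi_2=a_1a_2^\top$ and
$$(I+2T_x)a_1=(I+2T_x)a_2=a_1+a_2+a_3.$$
Therefore
$$xx^\top=(I+2T_x)\cdot\tfrac23\Pi_1T_x\Pi_2\cdot(I+2T_x).$$
Each outer factor is a unit-norm combination of $\sqrt2I$ and the matrices $2\sqrt2T_i$. The middle factor is a unit-norm combination of the matrices $\frac23\Pi_1T_i\Pi_2$. Take the corresponding triple products. They satisfy $\sum B_\nu^\top B_\nu\preceq\frac49K(2+8K)^2I\preceq45K^3I$. ∎

Let $H$ be a Euclidean space, and let $X\succeq0$ act on $H\otimes\mathbb R^n$. Define the *closure* $\mathrm{cl}_\varepsilon(X)$ as the span of the eigenvectors of $(\mathrm{id}\otimes\Psi_\varepsilon)(X)$ with eigenvalue greater than $\varepsilon^2$.

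**Lemma 6.** We have $\dim\mathrm{cl}_\varepsilon(X)\le D(\varepsilon)\operatorname{tr}X$. If $ww^\top\preceq X$, then
$$\operatorname{dist}\big((I\otimes xx^\top)w,\ \mathrm{cl}_\varepsilon(X)\big)\le\varepsilon(1+|w|).$$

*Proof.* The trace of $(\mathrm{id}\otimes\Psi_\varepsilon)(X)$ is at most $\varepsilon^2D(\varepsilon)\operatorname{tr}X$, which gives the dimension bound.

Put $w'=(I\otimes B)w$. Cauchy–Schwarz gives
$$w'w'^\top\preceq(\mathrm{id}\otimes\Psi_\varepsilon)(ww^\top)\preceq(\mathrm{id}\otimes\Psi_\varepsilon)(X).$$
So the component of $w'$ orthogonal to the closure has norm at most $\varepsilon$. Finally, $|w'-(I\otimes xx^\top)w|\le\varepsilon|w|$. ∎

The next lemma builds small spaces that nearly contain the tensor powers of $x$.

**Lemma 7.** Let $k\ge1$, $0<\delta<1$ and $\varepsilon'=\delta/(2kK)$. One can construct Euclidean spaces $H_0=\mathbb R,H_1,\dots,H_k$ and isometric embeddings $J_j:H_j\to H_{j-1}\otimes\mathbb R^n$ with
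$$\dim H_j\le n\,(KD(\varepsilon'))^k,$$
such that the vectors $z_0=1$ and $z_j=J_j^\top(z_{j-1}\otimes x)$ satisfy
$$|z_j|\le1,\qquad|J_jz_j-z_{j-1}\otimes x|\le\delta.\tag{3}$$
The time is polynomial in the dimension bound.

*Proof.* Take $H_1=\mathbb R^n$ and $J_1=I$. Define $\widehat Tv=\sum_iT_iv\otimes e_i$. Then $\|\widehat T\|\le\sqrt K$ and $(I\otimes xx^\top)\widehat Tv=T_xv\otimes x$.

Given $J_j$, put
$$V=(J_j^\top\otimes I)(I\otimes\widehat T)J_j:\ H_j\to H_j\otimes\mathbb R^n.$$
Let $H_{j+1}=\mathrm{cl}_{\varepsilon'}(VV^\top)$, and let $J_{j+1}$ be its inclusion. Since $\|V\|\le\sqrt K$, Lemma 6 gives $\dim H_{j+1}\le KD(\varepsilon')\dim H_j$.

Clearly $|z_j|\le1$. Let $\Delta_j=|J_jz_j-z_{j-1}\otimes x|$, so that $\Delta_1=0$. The vector $w=Vz_j/\lambda$ satisfies $ww^\top\preceq VV^\top$ and $|w|\le\sqrt K$. Also
$$(I\otimes xx^\top)w=\big(J_j^\top(I\otimes T_x/\lambda)J_jz_j\big)\otimes x.$$
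The matrix $T_x/\lambda$ is a contraction fixing $x$, so this vector is within $\Delta_j$ of $z_j\otimes x$. By Lemma 6,
$$\Delta_{j+1}=\operatorname{dist}(z_j\otimes x,H_{j+1})\le\Delta_j+\varepsilon'(1+\sqrt K)\le\Delta_j+\delta/k.$$
This proves (3). ∎

## 4. The algorithm

### Parameters

Put $\mu=\log^2K$ in case (a) and $\mu=\log K$ in case (b). For a large absolute constant $C$, set
$$\kappa=\tfrac1{100},\qquad\Gamma=4K\,D(\kappa^2/2),\qquad k=\lceil C\mu^2\rceil,\qquad\gamma=k^{-1/2},$$
$$\varepsilon=\frac1{300k\Gamma^2},\qquad D=D(\varepsilon),\qquad\delta=\frac{e^{-\sqrt k/8}}{k}.$$
In both cases $\Gamma=K^{O(1)}$ and $\log D=O(\mu\log C)$, with implied constants independent of $C$. Since $\sqrt k\ge\sqrt C\mu$, we can fix $C$ so that
$$\gamma\le\tfrac12,\qquad k\delta\le\frac1{300\Gamma^2D}.\tag{4}$$

Apply Lemma 7 with these $k$ and $\delta$. Here $\log(1/\varepsilon')=O(\mu)$, so
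$$\dim H_j\le n\,e^{O(\log^7K)}\ \text{ in case (a)},\qquad\dim H_j\le n\,e^{O(\log^3K)}\ \text{ in case (b)}.\tag{5}$$

### The relaxation

The variables are a vector $y\in\mathbb R^n$, a symmetric $n\times n$ matrix $P$, and symmetric matrices $X_j$ on $H_j$ for $1\le j\le k$. Abbreviate
$$A=I-\gamma(I-P),\qquad X_0=1,\qquad Y_j=X_{j-1}\otimes A.$$
The constraints are:

* **(S1)** $|y|^2\le1$, $\ P^2=P$, $\ \operatorname{tr}P\le D$.
* **(S2)** $(I-P)\Psi_\varepsilon(yy^\top)(I-P)\preceq\varepsilon^2I$.
* **(S3)** $X_j=J_j^\top Y_jJ_j$, $\ 0\preceq Y_j\preceq I$, $\ Y_j^2\preceq I$, for $1\le j\le k$.

**Every unit vector $y$ extends to a solution.** Take $P$ to be the projector onto $\mathrm{cl}_\varepsilon(yy^\top)$, and define the $X_j$ recursively.

Replace each inequality $E\succeq0$ by an equation $E=S^\top S$, with a new matrix variable $S$. Add a redundant ball constraint on all the variables, encoded in the same way. The result is a system of equations of degree at most four.

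A *pseudo-expectation* of even degree $d_0$ is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $d_0$. It satisfies $\tilde{\mathbb E}1=1$, is nonnegative on squares, and vanishes on multiples of the equations. These functionals form a compact convex set. For constant $d_0$, this set is described by a semidefinite program of size polynomial in (5).

Write $p\sqsubseteq p'$ if $p'-p$ is a sum of squares plus multiples of the equations, with all terms of degree at most $d_0$. Then $\tilde{\mathbb E}p\le\tilde{\mathbb E}p'$. We use three rules:

* Such inequalities can be added, and multiplied by nonnegative constants, without raising the degree.
* If $0\sqsubseteq p$ and $0\sqsubseteq p'$, then $0\sqsubseteq pp'$. The degrees add.
* If $\pm p\sqsubseteq a$ and $\pm p'\sqsubseteq a'$, then $\pm pp'\sqsubseteq aa'$. This follows from $2(aa'-pp')=(a-p)(a'+p')+(a+p)(a'-p')$.

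Each certificate below is a sum of terms involving a bounded number of multiplications. In particular, the arguments with $k$ steps are telescoping sums with constant coefficients. **A sufficiently large absolute constant $d_0$ therefore suffices**, and we fix one.

### The procedure

Put $N=n\dim H_k$ and $L=\log(2N)$. Write $\Pi_U$ for the projector onto a subspace $U$. Start with $U=\mathbb R^n$, and repeat the following *stage* until $U=\{0\}$.

1. Put $\tau=1/(K\dim U)$ and $T^U=T(\Pi_U\cdot,\Pi_U\cdot,\Pi_U\cdot)$. Find a pseudo-expectation minimizing $\|\tilde{\mathbb E}y^{\otimes3}-\tau T^U\|_F$.
2. Let $W$ be spanned by the eigenvectors of $\tilde{\mathbb E}[yy^\top+P/D]$ with eigenvalue greater than $\Gamma\tau$. Put
$$\Pi=I-\Pi_W,\qquad Q=\Pi P\Pi,\qquad F=Q\otimes X_k,\qquad\Sigma=\tilde{\mathbb E}F^2.$$
3. For each $\theta=2^i\sqrt L$ with integer $0\le i\le\lceil\log_2(5\Gamma/\tau)\rceil$, run $n(2N)^{50}$ independent trials:
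   * Sample a centered Gaussian symmetric matrix $G$ with $\mathbb E[G_{ab}G_{a'b'}]=\tilde{\mathbb E}[F_{ab}F_{a'b'}]$. This is a valid covariance because $\tilde{\mathbb E}$ is nonnegative on squares.
   * Compute a top unit eigenvector $\phi$ of $\theta G-\frac{\theta^2}2\Sigma$.
   * Put $h=\phi^\top(Q\otimes I)\phi$. Add an orthonormal eigenbasis of $Z=\tilde{\mathbb E}[hQ]$ to a list.
4. Replace $U$ by $\mathrm{cl}_{\kappa^2/2}(\Pi_W)$.

Output the listed vector $u$ with the largest $\|T_u\|$.

The matrix in step 2 is positive semidefinite with trace at most $2$. Hence $\dim W\le2K\dim U/\Gamma$. By Lemma 6 and the choice of $\Gamma$, step 4 at least halves $\dim U$. So there are at most $1+\log_2n$ stages, and (5) gives the running times in Theorem 4.

## 5. Analysis

### 5.1 A good stage

Call a stage *good* if $\operatorname{dist}(x,U)\le\kappa$ and $|\Pi_Wx|<\kappa$.

**Lemma 8.** Some stage is good.

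*Proof.* Suppose $|\Pi_Wx|\ge\kappa$ at some stage. The unit vector $w=\Pi_Wx/|\Pi_Wx|$ satisfies $ww^\top\preceq\Pi_W$ and $xx^\top w=|\Pi_Wx|\,x$. By Lemma 6, $x$ is within $\kappa^2/|\Pi_Wx|\le\kappa$ of the next subspace $U$.

If no stage were good, induction would put $x$ within $\kappa$ of every $U$. This is impossible for the final subspace $\{0\}$. ∎

Fix a good stage and put $x'=\Pi x$, so that $|x-x'|<\kappa$. From now on $x$, $x'$ and the $z_j$ are fixed real vectors. Define the following polynomials in the variables of the relaxation:
$$s=\langle x,y\rangle,\qquad r=\langle x',y\rangle,\qquad b=x^\top(I-P)x,\qquad q=x^\top Qx,$$
$$\alpha=1-\gamma b,\qquad\xi_j=z_j^\top X_jz_j,\qquad\eta_j=|X_jz_j|^2.$$
The definition of $W$ gives
$$\tilde{\mathbb E}r^2\le\Gamma\tau,\qquad\tilde{\mathbb E}Q\preceq\Gamma D\tau I.\tag{6}$$

**Lemma 9.** $\tilde{\mathbb E}[r^2s^2]\ge0.49\,\tau/\Gamma$.

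*Proof.* The tensor $M=\tilde{\mathbb E}y^{\otimes3}$ is the projection of $\tau T^U$ onto a convex set containing $v^{\otimes3}$ for every unit $v$. Also $\|T^U\|_F^2\le K\dim U=1/\tau$. Therefore, for every unit $v$,
$$\langle\tau T^U-M,v^{\otimes3}\rangle\le\langle\tau T^U-M,M\rangle\le\tfrac14\tau^2\|T^U\|_F^2\le\tau/4.$$
Banach's theorem gives $\|\tau T^U-M\|\le\tau/4$.

The vectors $\Pi_Ux'$ and $\Pi_Ux$ have norm at most $1$, and lie within $2\kappa$ and $\kappa$ of $x$ respectively. By trilinearity, $T^U(x',x',x)\ge\lambda(1-5\kappa)\ge0.95$. Hence
$$\tilde{\mathbb E}[r^2s]=M(x',x',x)\ge0.7\,\tau.$$
Cauchy–Schwarz gives $(\tilde{\mathbb E}[r\cdot rs])^2\le\tilde{\mathbb E}r^2\cdot\tilde{\mathbb E}[r^2s^2]$. Now use (6). ∎

### 5.2 Basic certificates

**Lemma 10.** Each of $r^2,s^2,b,q,\alpha,\xi_j,\eta_j$ lies between $0$ and $1$ in the order $\sqsubseteq$. Moreover, for $1\le j\le k$,
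$$s^2b\sqsubseteq2\varepsilon,\tag{7}$$
$$1-q\sqsubseteq2b+\tfrac18,\tag{8}$$
$$\pm(\xi_j-\alpha\xi_{j-1})\sqsubseteq2\delta,\tag{9}$$
$$\eta_j\sqsubseteq(1+\gamma^2)\alpha^2\eta_{j-1}+2\delta.\tag{10}$$

*Proof.* Equalities here are modulo the equations of the system.

*The bounds.* We have $b=|(I-P)x|^2$ and $1-b=|Px|^2$. Similarly, $q=|Px'|^2$ and
$$1-q=|x-x'|^2+|(I-P)x'|^2.$$
This bounds $b$, $\alpha$ and $q$. The bounds on $r^2$ and $s^2$ follow from $|y|^2\sqsubseteq1$. We have $\xi_0=\eta_0=1$. For $j\ge1$, put $u=J_jz_j$. Then $\xi_j=u^\top Y_ju$ and $\eta_j=|J_j^\top Y_ju|^2\sqsubseteq u^\top Y_j^2u$, so (S3) bounds these too.

*Proof of (7).* Put $w=(I-P)x$ and $E=xx^\top-B$, where $B$ belongs to the $\varepsilon$-filter. Then $sb=w^\top By+w^\top Ey$. Cauchy–Schwarz, which has a sum-of-squares proof, and (S2) give
$$(w^\top By)^2\sqsubseteq\sum_\nu(w^\top B_\nu y)^2=w^\top\Psi_\varepsilon(yy^\top)w\sqsubseteq\varepsilon^2.$$
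Also $(w^\top Ey)^2\sqsubseteq|w|^2|Ey|^2\sqsubseteq\varepsilon^2$. Hence $(sb)^2\sqsubseteq4\varepsilon^2$, and
$$s\cdot sb\sqsubseteq\varepsilon s^2+\frac{(sb)^2}{4\varepsilon}\sqsubseteq2\varepsilon.$$

*Proof of (8).* We have $|(I-P)x'|^2\sqsubseteq2b+2\kappa^2$. So $1-q\sqsubseteq2b+3\kappa^2$.

*Proof of (9) and (10).* Put $v=z_{j-1}\otimes x$. By (3), the absolute values of the eigenvalues of $uu^\top-vv^\top$ sum to at most $2\delta$. Diagonalize this fixed matrix and apply (S3) to each eigenvector. This gives
$$\pm(u^\top Yu-v^\top Yv)\sqsubseteq2\delta\qquad\text{for }Y=Y_j\text{ and }Y=Y_j^2.$$
Since $v^\top Y_jv=\alpha\xi_{j-1}$, we obtain (9). For (10), note that $v^\top Y_j^2v=\eta_{j-1}|Ax|^2$ and
$$|Ax|^2=\alpha^2+\gamma^2b(1-b)\sqsubseteq\alpha^2+\gamma^2/4\sqsubseteq(1+\gamma^2)\alpha^2.$$
The last step uses $\frac12\sqsubseteq\alpha$. ∎

### 5.3 The variance comparison

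Define
$$\zeta=x\otimes z_k,\qquad f=\zeta^\top F\zeta=q\xi_k,\qquad\sigma^2=\tilde{\mathbb E}f^2\le1.$$
Thus $\sigma^2$ is the variance of $\zeta^\top G\zeta$, while $\zeta^\top\Sigma\zeta=\mathbb E|G\zeta|^2$. The key fact is that these two quantities are comparable.

**Lemma 11.** $\sigma^2\ge\tau/(5\Gamma)$ and $\zeta^\top\Sigma\zeta\le7\sigma^2$.

*Proof of the first bound.* By (9), $\xi_{j-1}-\xi_j\sqsubseteq\gamma b+2\delta$. Summing over $j$ gives $1-\xi_k\sqsubseteq k\gamma b+2k\delta$. Together with (8) and (4), this yields
$$1-f\sqsubseteq(1-q)+(1-\xi_k)\sqsubseteq3kb+\tfrac14.$$
Since $1-f^2\sqsubseteq2(1-f)$, we get $\frac12\sqsubseteq f^2+6kb$. Multiply by $r^2s^2$ and use (7):
$$\tfrac12r^2s^2\sqsubseteq f^2+12k\varepsilon r^2.$$
By Lemma 9 and (6),
$$\sigma^2\ge0.245\,\tau/\Gamma-12k\varepsilon\Gamma\tau=0.205\,\tau/\Gamma.$$

*Proof of the second bound.* We first compare $\eta_k$ with $\xi_k^2$. Factoring a difference of squares and using (9) gives $\alpha^2\xi_j^2\sqsubseteq\xi_{j+1}^2+4\delta$. Combining this with (10), for $0\le j<k$,
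$$\eta_{k-j}\,\xi_j^2\sqsubseteq(1+\gamma^2)\,\eta_{k-j-1}\,\xi_{j+1}^2+10\delta.$$
Multiply by $(1+\gamma^2)^j$ and sum over $j$. Since $(1+\gamma^2)^k\le e$,
$$\eta_k\sqsubseteq e\,\xi_k^2+10ek\delta.\tag{11}$$

Next we show that $\xi_k$ is negligible unless $q$ is large. Put $t=b-\frac18$ and $\beta=1-\gamma/8$. Then $\pm t\sqsubseteq1$ and $\beta t-\alpha t=\gamma t^2$. By (9), for $1\le j\le k$,
$$t\,\xi_j\xi_k\sqsubseteq\alpha t\,\xi_{j-1}\xi_k+2\delta\sqsubseteq\beta\,t\,\xi_{j-1}\xi_k+2\delta.$$
Multiply by $\beta^{k-j}$ and sum over $j$. Since $\beta^k\le e^{-\sqrt k/8}=k\delta$,
$$t\,\xi_k^2\sqsubseteq\beta^k\,t\,\xi_k+2k\delta\sqsubseteq3k\delta.$$
Inequality (8) implies $1\sqsubseteq2q+4t$. Hence
$$\xi_k^2\sqsubseteq2q\xi_k^2+12k\delta.\tag{12}$$

Together, (11) and (12) give $\eta_k\sqsubseteq6q\xi_k^2+60k\delta$. Also $|Qx|^2=|\Pi Px'|^2\sqsubseteq q$. Therefore
$$\zeta^\top F^2\zeta=|Qx|^2\eta_k\sqsubseteq6f^2+60k\delta\,q.$$
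Take pseudo-expectations and apply (6), (4) and the first bound:
$$\zeta^\top\Sigma\zeta\le6\sigma^2+60k\delta\,\Gamma D\tau\le6\sigma^2+\frac{\tau}{5\Gamma}\le7\sigma^2.\qquad∎$$

### 5.4 Gaussian rounding

Since $\tau/(5\Gamma)\le\sigma^2\le1$, one of the values $\theta$ in step 3 satisfies $\sqrt L\le\theta\sigma\le2\sqrt L$. Fix this value.

**Lemma 12.** With probability at least $(2N)^{-45}$, a trial lists a unit vector $u$ with $|\langle u,x\rangle|\ge1/(10\Gamma D)$.

*Proof.* Put $g=\zeta^\top G\zeta$, which is normal with mean $0$ and variance $\sigma^2$. Write
$$G=\frac g{\sigma^2}\bar F+G',\qquad\text{where }\bar F=\mathbb E[gG]=\tilde{\mathbb E}[fF].$$
The Gaussian matrix $G'$ is uncorrelated with $g$, hence independent of it. Moreover, $\mathbb EG'^2=\Sigma-\bar F^2/\sigma^2\preceq\Sigma$. By (2) and Markov's inequality, with probability at least $1/2$,
$$\theta G'-\tfrac{\theta^2}2\Sigma\preceq L\,I.\tag{13}$$
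Independently, with probability at least $\sqrt{L/(2\pi)}\,e^{-81L/2}$,
$$8\sqrt L\le g/\sigma\le9\sqrt L.\tag{14}$$
Both events hold with probability at least $(2N)^{-45}$. Assume they do.

Put $a=\theta\sigma/\sqrt L\in[1,2]$. By Lemma 11 and (14),
$$\zeta^\top\big(\theta G-\tfrac{\theta^2}2\Sigma\big)\zeta\ge(8a-\tfrac72a^2)L\ge2L.$$
Since $|\zeta|\le1$, the top eigenvalue is at least $2L$. By (13), its eigenvector $\phi$ satisfies
$$\frac{\theta g}{\sigma^2}\,\phi^\top\bar F\phi\ge L.$$
As $0<\theta g\le18L$, it follows that $\phi^\top\bar F\phi\ge\sigma^2/18$.

Put $\psi=(P\Pi\otimes I)\phi$. Modulo the equations, $h=|\psi|^2$ and $\phi^\top F\phi=\psi^\top(I\otimes X_k)\psi$. So (S3) gives $0\sqsubseteq\phi^\top F\phi\sqsubseteq h$. Also $0\sqsubseteq f\sqsubseteq q$. Consequently
$$x^\top Zx=\tilde{\mathbb E}[hq]\ge\tilde{\mathbb E}[f\,\phi^\top F\phi]=\phi^\top\bar F\phi\ge\frac\tau{90\Gamma}.$$

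On the other hand, $Z\succeq0$ and $\operatorname{tr}Q\sqsubseteq\operatorname{tr}P\sqsubseteq D$. By (6),
$$\operatorname{tr}Z\le D\,\tilde{\mathbb E}h\le\Gamma D^2\tau.$$
The quotient $x^\top Zx/\operatorname{tr}Z$ is a weighted average of $\langle u,x\rangle^2$ over the eigenbasis of $Z$. So some eigenvector has $\langle u,x\rangle^2\ge1/(90\Gamma^2D^2)$. ∎

**Proof of Theorem 4.** With probability at least $1-2^{-n}$, some trial of a good stage lists a vector as in Lemma 12. For that vector,
$$\|T_u\|\ge|T(u,x,x)|=\lambda|\langle u,x\rangle|\ge\frac{\lambda}{10\Gamma D}=e^{-O(\mu)}\|T\|.$$
The running time was bounded in Section 4. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** First let $T$ be symmetric, trilinear and nonzero. Put $K=\Lambda^2$, and scale $T$ so that $\|T\|_\flat^2=K$. A top unit eigenvector $v$ of $\sum T_i^2$ satisfies
$$\|T_v\|\ge\|T_v\|_F/\sqrt n=\Lambda/\sqrt n.$$
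If $\|T\|<1$, this gives ratio $\sqrt n/\Lambda$. If $\|T\|\ge1$, Theorem 4(a) gives ratio $e^{O(\log^2\Lambda)}$. This is at most $\sqrt n/\Lambda$ when $c$ is small enough.

Run both procedures, keep the better vector $u$, and complete it with the top singular vectors of $T_u$. The dimension and time bounds in Sections 3 and 4 do not use the assumption $\|T\|\ge1$. Symmetrization extends the result to all trilinear forms at a constant loss.

For $d>3$, expand the first $d-3$ optimal vectors in the standard basis. Each has $\ell_1$ norm at most $\sqrt n$. So one of the $n^{d-3}$ trilinear forms
$$\mathcal A(e_{i_1},\dots,e_{i_{d-3}},\cdot,\cdot,\cdot)$$
has norm at least $n^{-(d-3)/2}\|\mathcal A\|$. Apply the trilinear algorithm to all of them. ∎

**Proof of Theorem 3.** Let $\mathcal A(u,v,w)=u^\top\iota(w)v$. Unit vectors of value $t>0$ give a matrix $\iota(w)\in\mathcal S$ of stable rank at most $1/t^2$.

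Use an eigenvalue computation to test whether some unit $u$ has $\|\mathcal A(u,\cdot,\cdot)\|_F^2\ge\Lambda$. Such a matrix has rank at most $n$, so its top singular vectors give value at least $\sqrt{\Lambda/n}$, and we are done. Do the same for the second argument.

If both tests fail, let $T$ be the tensor of $\mathcal S$. For $v=(v_1,v_2,v_3)$,
$$\|T_v\|_F^2=\tfrac32\big(\|\mathcal A(v_1,\cdot,\cdot)\|_F^2+\|\mathcal A(\cdot,v_2,\cdot)\|_F^2+|v_3|^2\big)\le\tfrac32\Lambda|v|^2.$$
Apply Theorem 4(b) with $K=\frac32\Lambda$, in dimension at most $n^2+2n$. It yields stable rank $\Lambda^{O(1)}$, which is at most $n/\Lambda$ when $c$ is small enough. ∎

**Proof of Corollary 2.**

*Part 1.* We use the polarization argument of [1]. If $\check p$ is the symmetric multilinear form of $p$, then for independent uniform signs $\omega_i$,
$$d!\,\check p(v_1,\dots,v_d)=\mathbb E\Big[\omega_1\cdots\omega_d\;p\Big(\sum_i\omega_iv_i\Big)\Big].$$
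So if the $v_i$ are unit vectors of positive value, some normalized signed sum $v$ satisfies
$$|p(v)|\ge d!\,d^{-d}\,\check p(v_1,\dots,v_d).\tag{15}$$
For odd $d$, apply Theorem 1 to $\check p$, and replace $v$ by $-v$ if necessary.

For even $d$, put $\Delta=p_{\max}-p_{\min}$ and fix any unit $v_0$. If $p(v_0)-p_{\min}\ge\Delta/(4R)$, then $v_0$ suffices. Otherwise, apply Theorem 1 to the multilinear form of $p-p(v_0)|\cdot|^d$. This gives unit vectors $v_i$ of value at least $\Delta/(2R)$.

By Banach's theorem, the multilinear form of $|\cdot|^d$ has norm $1$. So the same vectors have value at least $\Delta/(4R)$ for the multilinear form of $p-p_{\min}|\cdot|^d$. Apply (15) to this nonnegative form. The best of $v_0$ and the normalized signed sums then has the required value.

*Part 2.* Identify $\mathbb C^n$ with $\mathbb R^{2n}$. A real-valued general conjugate form is then a real form of the same degree. The real part of a complex multilinear form is a real multilinear form. Apply Part 1 and Theorem 1.

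*Part 3.* The nuclear norm $\|\cdot\|_*$ is dual to the spectral norm, and $\|\mathcal A\|_F\le\|\mathcal A\|_*\le n^{d/2}\|\mathcal A\|_F$. Given $t>0$, run the following standard convex hull iteration from $Y=0$.

Put $E=\mathcal A-Y$. By Theorem 1, find a unit rank-one tensor $S$ with $\langle E,S\rangle\ge\|E\|/R$. If $\langle E,tRS\rangle<\langle E,\mathcal A\rangle$, then $\|\mathcal A\|_*>t$, and we stop. Otherwise, move $Y$ to the point of the segment $[Y,tRS]$ nearest to $\mathcal A$.

This keeps $\|Y\|_*\le tR$ and lowers $\|E\|_F^2$ by at least $\|E\|_F^4/(2tR)^2$. After $\lceil4R^2n^d\rceil$ steps we have $\|E\|_F\le tn^{-d/2}$, so $\|\mathcal A\|_*\le(R+1)t$. Doubling $t$ from $\|\mathcal A\|_F$ determines $\|\mathcal A\|_*$ within a factor $2(R+1)$. Repeating each call makes the total failure probability at most $2^{-n}$. ∎

## 7. What remains open

Theorem 1 does not lower the exponent $(d-2)/2$. The obstacle in this proof is the filter cost $K^{O(\log(1/\varepsilon))}$ in Lemma 5(a). Filters of cost $(K/\varepsilon)^{O(1)}$ would lower the exponent in quasi-polynomial time, as they do in Theorem 3.

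The proof also relies on second-order optimality on the Euclidean sphere. It gives no improvement for the hypercube, or for the roots-of-unity and unit-circle models of [5].
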